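# Solitary water waves with handles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct fully localized solitary waves for the three-dimensional irrotational capillary-gravity water wave problem on deep water whose free surface is a plane with any given number of handles. Each handle is the wall of a thin tunnel of air, which follows a half circle and opens to the atmosphere at both ends. The water circulates around the tunnels. The waves have finite energy, reach any prescribed depth, and exist at every sufficiently small speed. They realize Helmholtz's half vortex rings, with hollow cores, as exact solutions, and their speed obeys a formula of Kelvin–Hicks type. The proof joins thin hollow vortex rings to the flat surface through an explicit capillary funnel.

## 1. Introduction

We study traveling waves on a three-dimensional body of water and ask which shapes their free surface can take. A *fully localized solitary wave* is a disturbance of finite energy that moves at constant speed and decays in every horizontal direction. The existence theory for such waves assumes that the surface is a graph, although the equations of motion do not require this.

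A candidate for a more complicated wave is as old as vortex theory. At the end of his 1858 memoir, Helmholtz [12] observes that a spoon drawn along the surface of a liquid leaves behind half a vortex ring, whose two ends travel on the surface. Each end pulls the surface down into a dimple; see [15] for observations. Helmholtz treats the surface as a fixed plane. To our knowledge, it has remained open whether such a half ring exists as an exact solution of the free boundary problem.

We prove that it does, with surface tension and with a hollow core. The two dimples are then joined by a tunnel of air, so the free surface has a handle. More generally, we obtain solitary waves of every genus $N\ge1$.

Fully localized capillary-gravity waves were first constructed in finite depth, by Groves and Sun [10] and in [2, 3]. On deep water they were obtained by Buffoni, Groves and Wahlén [4]. All of these waves are graphs of small amplitude, and their speeds are close to the least linear phase speed. Without surface tension, Lokharu and Nilsson [16] exclude fully localized graphs under mild assumptions. Beyond small amplitude, Hilder, To and Wahlén [13] recently found global branches of doubly periodic waves. These are again graphs, and overhanging three-dimensional waves are left open in Section 5 of that work. Periodic ones have been computed in [1].

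Much more is known in two dimensions. There are overhanging waves [6, 7], and waves that carry submerged point vortices, vortex patches or hollow vortices [5, 21, 22]. These vortices do not touch the upper surface. We refer to [11] for a survey.

In an unbounded fluid without gravity, thin hollow vortex rings with surface tension were constructed by Meyer and Seis [18]. For unit density and surface tension, a ring of radius $\bar R$, core radius $\bar a$ and circulation $\Gamma$ moves approximately with the speed
$$
\frac{\Gamma}{4\pi\bar R}\Big(\log\frac{8\bar R}{\bar a}-\frac12\Big)+\frac{\pi\bar a}{\Gamma\bar R},\tag{1.1}
$$
as predicted by Moore and Saffman [19]. That construction relies on axial symmetry, which both gravity and the upper surface destroy.

### 1.1. The mathematical model

The water occupies a domain $\mathcal D\subset\mathbb R^3$ with boundary $\mathcal S$ and outer unit normal $n$. We write $H=\operatorname{div}_{\mathcal S}n$ for the mean curvature. Gravity acts in the direction $-e_z$, and we choose units in which density, gravity and surface tension equal one. An irrotational wave with speed $c$ in the direction $e_x$ and fluid velocity $\bar u$ solves
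$$
\begin{aligned}
\operatorname{div}\bar u=0,\quad \operatorname{curl}\bar u&=0&&\text{in }\mathcal D,\\
(\bar u-ce_x)\cdot n&=0&&\text{on }\mathcal S,\\
H+z+\tfrac12|\bar u|^2-c\bar u_x&=0&&\text{on }\mathcal S.
\end{aligned}\tag{1.2}
$$
Subscripts denote components. The last equation combines the laws of Bernoulli and Young–Laplace, with the same air pressure on all of $\mathcal S$. If $\mathcal D$ is not simply connected, the velocity potential may be multivalued.

We call a solution a *solitary wave* if two conditions hold. First, $\bar u\in L^2(\mathcal D)$ and $\bar u$ tends to zero at infinity. Second, outside a bounded set, $\mathcal D$ is the region below the graph of an $H^1$ function that tends to zero together with its gradient.

Given radii $0<\bar R_1<\dots<\bar R_N$, we set for $i\neq j$
$$
G_{ij}=\frac1{4\pi}\int_0^{2\pi}\frac{\bar R_i(\bar R_i-\bar R_j\cos t)}{(\bar R_i^2+\bar R_j^2-2\bar R_i\bar R_j\cos t)^{3/2}}\,dt .
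$$
This is the speed that a circular filament of radius $\bar R_i$ and unit circulation induces on the concentric, coplanar circle of radius $\bar R_j$.

**Theorem 1.1** (First formulation). *Let $N\geq1$ and $0<\bar R_1<\dots<\bar R_N$ be given. There is $c_0>0$ such that for every $c\in(0,c_0)$, problem (1.2) has a smooth solitary wave with the following properties.*

1. *The free surface is connected, embedded, symmetric in $x$ and in $y$, and diffeomorphic to a plane with $N$ handles.*
2. *As $c\to0$, it converges in the Hausdorff distance to the union of the plane $\{z=0\}$ and the half circles $\{x=0,\ y^2+z^2=\bar R_j^2,\ z\le0\}$.*
3. *The circulation around the $j$-th handle is $\Gamma_j=(2\pi\bar R_j+o(1))\,c/|\log c|$. Away from its ends, this handle is an asymptotically circular tube of radius $\bar a_j=\Gamma_j^2/(8\pi^2)$, and*
$$
c=\frac{\Gamma_j}{4\pi\bar R_j}\log\frac{8\bar R_j}{\bar a_j}+\sum_{i\ne j}G_{ij}\Gamma_i,\qquad j=1,\dots,N.\tag{1.3}
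$$

The first term in (1.3) is (1.1) evaluated at $\Gamma^2=8\pi^2\bar a$. This relation says that the core is at atmospheric pressure. The sum is the classical interaction of coaxial rings [8].

As far as we know, these are the first fully localized three-dimensional solitary waves that are not graphs. They lie far from the regime of [4], where $c$ is close to $\sqrt2$, and their depth $\bar R_N$ is arbitrary. We make no claim about their stability.

### 1.2. The perturbative setting

We define $\varepsilon\ll1$ and $L$ by
$$
c=\varepsilon^{1/2}L,\qquad L=\log(1/\varepsilon).
$$
We divide lengths by $\varepsilon$ and multiply velocities by $\varepsilon^{1/2}$. The speed becomes $W=\varepsilon L$ and the radii become $R_j=\bar R_j/\varepsilon$. For a domain $\Omega$ with boundary $\Sigma$ and a vector field $u$, we set
$$
U=u-We_x,\qquad \mathcal B=H+\varepsilon^2z+\tfrac12|u|^2-Wu_x .
$$
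Then (1.2) reads
$$
\operatorname{div}u=0,\quad\operatorname{curl}u=0\quad\text{in }\Omega,\qquad U\cdot n=0,\quad\mathcal B=0\quad\text{on }\Sigma.\tag{1.4}
$$

With $\Gamma_j=2\pi\varepsilon^{1/2}\kappa_j$, formula (1.3) becomes
$$
W=\frac{\kappa_j}{2R_j}\log\frac{8R_j}{a_j}+2\pi\varepsilon\sum_{i\neq j}G_{ij}\kappa_i,\qquad a_j=\frac{\kappa_j^2}2 .\tag{1.5}
$$
After division by $\varepsilon L$, this system has the form $\kappa_j/(2\bar R_j)=1+L^{-1}f_j(\kappa_1,\dots,\kappa_N)$, where the $f_j$ are smooth and independent of $\varepsilon$. By the implicit function theorem it has a solution $\kappa_j=2\bar R_j+O(1/L)$, which we fix.

Let $C_j$ be the full circle $\{x=0,\ y^2+z^2=R_j^2\}$. Let $b_j$ be its Biot–Savart field with circulation $2\pi$, oriented so that $b_j(0)\cdot e_x>0$. From now on,
$$
u=\sum_{j=1}^N\kappa_jb_j,
$$
and $\Omega$ is the explicit domain defined in Section 3.2. It is essentially the lower half space with tunnels of radii $a_j$ along the circles $C_j$.

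Given a vector field $X$ and a function $\varphi$ on $\Omega$, we set
$$
\Phi=\mathrm{id}+X,\qquad \Omega_*=\Phi(\Omega),\qquad u_*\circ\Phi=(\nabla\Phi)^{-\top}(u+\nabla\varphi).\tag{1.6}
$$
The field $u_*$ is curl-free and has the same circulations as $u$. All quantities that belong to $(\Omega_*,u_*)$ carry a star.

**Theorem 1.2** (Precise formulation). *There is $C>0$ such that for all small $\varepsilon$ there are $X$ and $\varphi$ with*
$$
\|\nabla X\|_{C^{1/2}}+\|\nabla\varphi\|_{C^{1/2}}+\|\nabla\varphi\|_{L^2}\le\varepsilon^{1/2}L^C,\qquad\|X\|_{L^\infty}\le L^C,
$$
*for which $\Phi$ is an embedding of $\overline\Omega$ and $(\Omega_*,u_*)$ is a smooth solitary wave solution of (1.4). The map $\Phi$ commutes with the reflections in $x$ and in $y$.*

### 1.3. Strategy of the proof

We glue model solutions and correct the error by a contraction argument, in the tradition of [14, 7]. Where a tunnel meets the plane, the model is an explicit axisymmetric funnel. Along the tunnel, the speed relation (1.5) cancels the force in the translation mode, as it does for the closed rings of [18].

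The first difficulty is the linearization at the funnel, which is nonlocal. We bound the nonlocal term separately in each cross-section. This leaves a family of Sturm–Liouville forms, and translations of the funnel provide positive solutions for them. On the cylinder, the underlying effect is the stabilization by circulation found by Ponstein [20].

The second difficulty is that the tunnels have length of order $1/\varepsilon$, so bending them costs little energy. We cannot show that their displacement is small compared with their radius. We therefore move a large neighborhood of each tunnel along with it, so that only the gradient of the displacement needs to be small.

We take this bending to be inextensible, up to one dilation for each ring. The momentum term in the second variation is then positive on the bendings and negative on the dilations. In both cases it beats the remaining lower-order terms by a factor $L$, and this gives invertibility.

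The approximate solution has an error of order $\varepsilon^{1/2}$, while all our estimates lose only powers of $L$.

## 2. Preliminaries and notation

### 2.1. Notation

Throughout, $\varepsilon$ is sufficiently small and constants are independent of $\varepsilon$.

- We write $f\lesssim g$ for $f\le Cg$, and $f\lessapprox g$ for $f\le CL^Cg$.
- We use the weights $d=1+\operatorname{dist}(\cdot,\bigcup_jC_j)$ and $w=\varepsilon+1/d$, and we set $\langle t\rangle=1+t$.
- The statement $f=\mathcal O(g)$ means $|\nabla^kf|\lessapprox g\,d^{-k}$ for every $k\ge0$, with constants depending on $k$. The symbol $O(g)$ has its usual meaning.
- Cylindrical coordinates are given by $(y,z)=-\rho(\cos\theta,\sin\theta)$. The field $u$ is axisymmetric and $u\cdot e_\theta=0$.
- Near $C_j$ we use the tube coordinates $(r,\alpha,s)$, where $x=r\cos\alpha$, $\rho-R_j=r\sin\alpha$ and $s=R_j\theta$. The frames $(e_x,e_\rho,e_\theta)$ and $(e_r,e_\alpha,e_\theta)$ are positively oriented. Near a single circle we drop the index $j$.
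- We fix a small $\delta>0$ such that the tubes $\{r<10\delta/\varepsilon\}$ are disjoint and avoid the $x$-axis.
- We fix an even cutoff $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Near $C_j$ we set $\chi_j=\chi(\varepsilon r/\delta)$. The part of $\Omega$ where $\delta/(2\varepsilon)\le r\le\delta/\varepsilon$ for some $j$ is denoted by $K$.
- On a surface, $A=\nabla_\Sigma n$ is the second fundamental form, and $F_\tau$ is the tangential part of a vector $F$.
- Hölder norms are uniformly local, that is, suprema over balls of a fixed radius.

### 2.2. The field of the filaments

**Lemma 2.1.** *Outside the tubes $\{r<a_j\}$ we have $u=\mathcal O(d^{-1}\langle\varepsilon d\rangle^{-2})$, and hence $|U|\lessapprox w$. For $a\le r\le\delta/\varepsilon$,*
$$
U=\frac\kappa re_\alpha+\frac\kappa{2R}\Big(\log\frac ar\;e_x-\cos\alpha\;e_r\Big)+\mathcal O(\varepsilon^2r).\tag{2.1}
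$$

*Proof.* We have $b=\rho^{-1}(\partial_\rho\Psi\,e_x-\partial_x\Psi\,e_\rho)$, where
$$
\Psi=\sqrt{\rho R}\,F\Big(\frac{r^2}{\rho R}\Big),\qquad F(t)=\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\sqrt{2(1-\cos\vartheta)+t}} .
$$
For small $t$, one has $F(t)=\log(8/\sqrt t)-2+f_1(t)+f_2(t)\log t$, with smooth $f_1,f_2$ that vanish at $0$; see [18, Lemma 5.1]. With $\Lambda=\log(8R/r)$ it follows that
$$
\Psi=R(\Lambda-2)+\tfrac12r\sin\alpha\,(\Lambda-1)+\mathcal O(\varepsilon r^2),
$$
$$
b=\frac{e_\alpha}r+\frac{\Lambda e_x-\cos\alpha\,e_r}{2R}+\mathcal O(\varepsilon^2r).
$$
For $i\ne j$, we have $b_i=2\pi\varepsilon G_{ij}e_x+\mathcal O(\varepsilon^2r)$ near $C_j$. Inserting (1.5) gives (2.1). The global bound follows from scaling and from the cubic decay of the field of a ring. ∎

## 3. Geometric lemmata

### 3.1. The funnel

In this subsection, $(r,\alpha,s)$ are straight cylindrical coordinates and $\kappa^2=2a$. We look for a domain $\{r>h(s)\}$ on which $\kappa e_\alpha/r$ solves (1.4) with zero gravity and zero speed. The only condition is $H+a/r^2=0$.

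Let $\nu=(1+h'^2)^{-1/2}$. Let $l$ be the arc length along a meridian, and set $\Delta_0=h^{-1}\partial_l(h\,\partial_l)$. For $m\in\mathbb N_0$ define
$$
V=-|A|^2+\frac{2a\nu}{h^3},\qquad V_m=V+\frac{m^2}{h^2}-\frac{2am}{\nu h^3}.
$$

**Lemma 3.1.** *There is a smooth decreasing bijection $h:\mathbb R\to(a,\infty)$ with*
$$
h\nu=a\big(1+\log(h/a)\big).\tag{3.1}
$$
*It satisfies $H+a/h^2=0$, and $h-a$ decays exponentially with all derivatives as $s\to\infty$. Its inverse $s=-Z(r)$, normalized by $Z(2a)=0$, satisfies $|Z^{(k)}|\lesssim r^{-k}\log(r/a)$ for $r\ge2a$ and $k\geq1$. Moreover,*
$$
(-\Delta_0+V_0)\sqrt{1-\nu^2}=0,\qquad(-\Delta_0+V_1)\nu=0,\qquad V_m-V_1\ge\frac{(m-1)^2}{h^2}\quad(m\ge1).\tag{3.2}
$$
*Finally, $|V_0|+|V_1|\lesssim h^{-2}$, $V_0\to a^{-2}$ as $s\to\infty$, and $V_1>0$ where $h$ is large.*

*Proof.* Equation (3.1) defines $\nu$ as a function of $h$. It decreases from $1$ to $0$ on $(a,\infty)$ and equals $1-(h-a)^2/(2a^2)+\dots$ near $a$. Hence the right-hand side of $h'=-(\nu^{-2}-1)^{1/2}$ is smooth on $[a,\infty)$, has a simple zero at $a$, and grows at most linearly. This gives $h$ and its decay. The bounds on $Z$ follow from $Z'=\nu(1-\nu^2)^{-1/2}$. Since $H=-(h\nu)'/(hh')$, differentiating (3.1) gives $H=-a/h^2$.

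Let $g=a/r^2$, so that $V=-|A|^2+\partial_ng$. For a constant vector $e$, the identity $\Delta_\Sigma n=\nabla_\Sigma H-|A|^2n$ and $H=-g$ yield
$$
(-\Delta_\Sigma+V)(n\cdot e)=e\cdot\nabla g .
$$
Taking $e$ along the axis gives the first identity in (3.2). Taking $e=\nabla(r\sin\alpha)$ gives the second, because then $n\cdot e=-\nu\sin\alpha$ and $e\cdot\nabla g=-2ah^{-3}\sin\alpha$. Next,
$$
V_m-V_1=\frac{m-1}{h^2}\Big(m+1-\frac{2a}{h\nu}\Big),
$$
and $h\nu\ge a$. The last assertions follow from the convergence to the cylinder, from $|V|\lesssim h^{-4}\log^2h$ for large $h$, and from $h\nu\to\infty$ as $h\to\infty$. ∎

### 3.2. The approximate surface

Let $Z_j$ be the funnel profile for $a=a_j$, and let $r_*=4\max_ja_j$. Write $\mathcal G=\frac12|u|^2-Wu_x$, and let $H[\eta]$ be the mean curvature of the graph of $\eta$. On the plane $\{z=0\}$, outside the discs $\{r<r_*/2\}$, set
$$
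\eta_0=\sum_j\chi_jZ_j(r).
$$
Let $S$ be the function $H[\eta_0]+\varepsilon^2\eta_0+\mathcal G|_{z=0}$, multiplied by $1-\chi(r/r_*)$ near each circle. It is smooth on the whole plane. We define
$$
\eta_1=-(-\Delta+\varepsilon^2)^{-1}S,\qquad\eta=\eta_0+\eta_1 .
$$

Since $H[Z]+\kappa^2/(2r^2)=0$, the expansion of $u$ in Section 2.2 gives
$$
|\nabla^kS|\lesssim\varepsilon L^2d^{-1-k}\langle\varepsilon d\rangle^{-2}.
$$
The kernel of $(-\Delta+\varepsilon^2)^{-1}$ has a logarithmic singularity and decays exponentially on the scale $1/\varepsilon$. Estimating the convolution, and using interior estimates on discs of radius comparable to $d$, we obtain
$$
|\eta_1|\lesssim L^2\langle\varepsilon d\rangle^{-3},\qquad\nabla\eta_1=\mathcal O(\varepsilon\langle\varepsilon d\rangle^{-4}).\tag{3.3}
$$
For $\varepsilon d\gg1$, one lets the derivatives fall on $S$ in the convolution.

We now attach a tunnel near the point $P=(0,-R,0)$, where $s=0$. The other end is obtained by the reflection $s\mapsto\pi R-s$. The graph of $\eta$ is given by $-\rho\sin(s/R)=\eta(x,-\rho\cos(s/R))$. Solving for $s$ and using (3.3), we find for $r_*\le r\le\delta/\varepsilon$ that it is
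$$
s=-Z(r)-\eta_1(P)+e_0(r,\alpha),\qquad e_0=\mathcal O(\varepsilon r).
$$

We translate $h$ so that its inverse is $-Z(r)-\eta_1(P)$. This is a shift by $O(L^2)$. Hence $h-a=O(\varepsilon^{10})$ in every $C^k$ for $s\ge L^3/2$. We cut off $h-a$ monotonically in that range, so that $h=a$ on $[L^3-2,\pi R/2]$, and we continue by $h(\pi R-s)=h(s)$. The relations in Lemma 3.1 then hold up to errors $O(\varepsilon^{10})$, supported where the cutoff acts.

Let $e=(1-\chi(r/(2r_*)))\,e_0$. For $s\le\pi R/2$, we say that the point with tube coordinates
$$
\big(r,\ \alpha,\ s+\chi(\varepsilon s/\delta)\,e(r,\alpha)\big)
$$
has *adapted coordinates* $(r,\alpha,s)$. In each tube $\{r<\delta/\varepsilon\}$, we define $\Omega$ by $r>h(s)$ in adapted coordinates. Outside the tubes, we define it by $z<\eta$. The two descriptions agree for $r\ge2r_*$.

Finally, $T\subset\Sigma$ denotes the union of the $N$ pieces of round tori
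$$
\{r=a,\ L^3-1\le s\le\pi R-L^3+1\}.
$$

**Proposition 3.2.** *The surface $\Sigma=\partial\Omega$ is a smooth embedded plane with $N$ handles, symmetric in $x$ and $y$. It has the following properties.*

*(a) The curvature of $\Sigma$ and its derivatives are uniformly bounded. There is $\tau_0>0$ such that $\Sigma$ has a tubular neighborhood of width $\tau_0$, and such that $\Sigma$ is a uniformly Lipschitz graph in the ball of radius $\tau_0d$ around each of its points. Moreover,*
$$
A=\mathcal O(d^{-2}),\qquad|\nabla_\Sigma z|\lessapprox d^{-1}\langle\varepsilon d\rangle^{-1}.
$$
*On $\Sigma\setminus T$ we have $|z|\lessapprox1$, and the integral of $d^{-2}$ over $(\Sigma\setminus T)\cap\{r<\delta/\varepsilon\}$ is $\lessapprox1$.*

*(b) The adapted coordinates define a uniformly bi-Lipschitz map from the straight model. For $r\le\varepsilon^{-1/4}$, the metric and the field $U$ differ from those of the funnel by $O(\varepsilon^{1/2})$ in every $C^k$.*

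*(c) On $\Sigma$ we have $\mathcal B=\mathcal O(\varepsilon d^{-2})$ and $U\cdot n=\mathcal O(\varepsilon d^{-1}\langle\varepsilon d\rangle^{-1})$.*

*(d) On $T$, the vector $\mathbf t=\mathcal Bn-(U\cdot n)u$ is orthogonal to $e_\theta$, and*
$$
\Big|\int_0^{2\pi}\mathbf t\cdot e_\rho\,\frac\rho R\,d\alpha\Big|\lessapprox\varepsilon^2 .
$$

*Proof.* Parts (a) and (b) follow from Lemma 3.1, from (2.1) and (3.3), and from the form $dr^2+r^2d\alpha^2+(\rho/R)^2ds^2$ of the metric in tube coordinates.

For (c), consider first $r\le3r_*$. There the metric and $U$ differ from those of the funnel by $\mathcal O(\varepsilon)$, and $\varepsilon^2z=\mathcal O(\varepsilon)$. So both errors are $\mathcal O(\varepsilon)$.

On the rest of $\Sigma$, the definition of $\eta_1$ gives
$$
\mathcal B=\big(H[\eta]-H[\eta_0]+\Delta\eta_1\big)+\big(\mathcal G|_{z=\eta}-\mathcal G|_{z=0}\big).
$$
The expression $H[\eta]+\Delta\eta$ is the divergence of a function of $\nabla\eta$ that vanishes to third order. Hence the first bracket is $\mathcal O(\varepsilon d^{-3})$. The function $\mathcal G=\mathcal O(d^{-2})$ depends only on $(x,\rho)$. In the tubes we have $\rho-|y|=\mathcal O(\varepsilon)$ on the graph, so the second bracket is $\mathcal O(\varepsilon d^{-3})$. Outside the tubes it is $\mathcal O(d^{-3})=\mathcal O(\varepsilon d^{-2})$.

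On the graph, $U\cdot n$ is a bounded multiple of $u_z-(U_x,U_y)\cdot\nabla\eta$. In the tubes,
$$
u_z=u_\rho z/\rho=\mathcal O(\varepsilon/d),\qquad U=\kappa e_\alpha/r+\mathcal O(\varepsilon),\qquad\nabla\eta=Z'e_r+\mathcal O(\varepsilon).
$$
The leading terms are orthogonal, so $U\cdot n=\mathcal O(\varepsilon/d)$. Outside the tubes, each term is $\mathcal O(d^{-2})$, because $u_z$ vanishes on $\{z=0\}$. This proves (c).

On $T$ we have $n=-e_r$ and $H=-1/a-\sin\alpha/\rho$. By (2.1) and $\kappa^2=2a$,
$$
U\cdot n=\frac{\kappa\cos\alpha}{2R}+\mathcal O(\varepsilon^2),\qquad\mathcal B=-\frac{\sin\alpha}R-\varepsilon^2R\sin\theta+\mathcal O(\varepsilon^2).
$$
Therefore
$$
\mathbf t\cdot e_\rho=\frac{\sin^2\alpha-\cos^2\alpha}R+\varepsilon^2R\sin\theta\sin\alpha+\mathcal O(\varepsilon^2).
$$
The explicit terms have mean zero in $\alpha$, and $\rho/R=1+O(\varepsilon)$. This proves (d). ∎

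### 3.3. Weighted inequalities

For a function on $\Sigma$ we set $\|\psi\|^2=\int_\Sigma(|\nabla\psi|^2+w^2\psi^2)$.

**Lemma 3.3.** *Let $\varphi$ be a function on $\overline\Omega$, $\psi$ a function on $\Sigma$, and $F$ a tangent field on $\Sigma$, all smooth with bounded support.*

*(a) If $\varphi$ is odd in $x$, then $\int_\Omega d^{-2}\varphi^2+\int_\Sigma d^{-1}\varphi^2\lesssim\int_\Omega|\nabla\varphi|^2$.*

*(b) For $0<\tau\le1$,*
$$
\Big|\int_\Sigma\varphi\operatorname{div}_\Sigma F\Big|\lesssim\|\nabla\varphi\|_{L^2}\Big(\tau^{1/2}\|w^{-1/2}\operatorname{div}_\Sigma F\|_{L^2}+\tau^{-1/2}\|w^{1/2}F\|_{L^2}\Big).
$$

*(c) $\|\psi\|_{L^2+L^\infty}\lessapprox\|\psi\|$.*

*Proof.* (a) In adapted coordinates, $\varphi$ has mean zero on each circle with $r$ and $s$ fixed. Wirtinger's inequality gives the bulk estimate in the tubes. Now multiply $\varphi$ by $1-\sum_j\chi_j$. The product is supported where $d\gtrsim|(x,y,z)|$, below a graph of small slope. Hardy's inequality in the half space completes the bulk estimate. The surface estimate follows from the scaled trace inequality on balls of radius comparable to $d$.

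(b) Cover $\Sigma$ with bounded overlap by balls whose radii $t_k$ are a small multiple of $\tau/w$. Let $\vartheta_k$ be a subordinate partition of unity with $|\nabla\vartheta_k|\lesssim1/t_k$. For any constants $\varphi_k$, the integral equals
$$
\sum_k\int_\Sigma(\varphi-\varphi_k)\operatorname{div}_\Sigma(\vartheta_kF).
$$
By the trace and Poincaré inequalities, $\varphi_k$ can be chosen so that the $L^2$ norm of $\varphi-\varphi_k$ on $\Sigma\cap\operatorname{supp}\vartheta_k$ is at most $Ct_k^{1/2}$ times that of $\nabla\varphi$ in a comparable ball. The Cauchy–Schwarz inequality gives the claim.

(c) Let $\psi^\flat(P)$ be the mean of $\psi$ over a surface ball of small fixed radius around $P$. Then $\|\psi-\psi^\flat\|_{L^2}\lesssim\|\nabla\psi\|_{L^2}$. Doubling the radius changes the mean by at most $C\|\nabla\psi\|_{L^2}$. After $O(L)$ doublings the radius is comparable to $1/w(P)$, and the mean is then at most $C\|w\psi\|_{L^2}$. Hence $|\psi^\flat|\lessapprox\|\psi\|$. ∎

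## 4. The variational formulation

### 4.1. The unknowns

Our unknown is a triple $v=(\xi,\psi,\varphi)$. The function $\xi$ bends the tunnels, $\psi$ is a normal displacement, and $\varphi$ corrects the velocity.

For each tunnel, choose equally spaced nodes $L^3=s_0<\dots<s_I=\pi R-L^3$, with spacing in $[1,2]$. We admit functions $\xi(s)$ that are constant on $(-\infty,s_0]$, on $[s_I,\infty)$, and on each interval $[s_i-\frac14,s_i+\frac14]$. They pass from one value to the next along a fixed smooth symmetric profile, and they satisfy $\xi(\pi R-s)=\xi(s)$.

Let $\bar\xi$ be the mean of $\xi$ over $(0,\pi R)$, and set
$$
\zeta(s)=-\frac1R\int_0^s(\xi-\bar\xi),\qquad\gamma=\xi e_\rho+\zeta e_\theta,\qquad\beta=\xi'-\frac\zeta R .
$$
The function $\zeta$ vanishes at $0$, $\pi R/2$ and $\pi R$. Using tube coordinates, we define $Y=\sum_j\chi_j\gamma_j(s)$ on the half space $\{z<\delta/\varepsilon\}$. Near each circle,
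$$
\gamma'=\beta e_\rho+\frac{\bar\xi}Re_\theta,\qquad M:=\nabla Y=\chi_j\frac R\rho\,\gamma'\otimes e_\theta+\gamma\otimes\nabla\chi_j .\tag{4.1}
$$

A function $\psi$ on $\Sigma$ defines the field $X_\psi(P+tn)=\chi(t/\tau_0)\psi(P)n(P)$, extended by zero. We set
$$
X=Y+X_\psi,\qquad\hat\varphi=\varphi-X_\psi\cdot u .
$$

We require $\psi$ to be even in $x$ and $y$, and $\varphi$ to be odd in $x$ and even in $y$. Let $E$ be the completion of the smooth triples of this kind with bounded support in the norm
$$
\|v\|^2=\|\xi\|^2+\|\psi\|^2+\|\nabla\varphi\|_{L^2}^2,
$$
where
$$
[\xi]^2=\varepsilon^2\sum_j\int_0^{\pi R_j}\xi_j^2\,ds,\qquad\|\xi\|^2=[\xi]^2+\sum_j\int_0^{\pi R_j}\xi_j'^2\,ds .
$$
Note that $\|\nabla\varphi-\nabla\hat\varphi\|_{L^2}\lesssim\|\psi\|$.

The functions $\xi$ and $\psi$ can describe the same motion of the surface. To remove this redundancy, fix a smooth even $k\ge0$ supported in $(-\frac14,\frac14)$ with integral one. For each node of each tunnel, set
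$$
\lambda_i(\psi)=\frac1\pi\iint\psi\;k(s-s_i)\sin\alpha\,d\alpha\,ds .
$$
We will add the penalty $\frac12\sum_i\lambda_i(\psi)^2$ to the energy and show in the end that it vanishes.

**Lemma 4.1.** *For $v\in E$ we have*
$$
\varepsilon\|\gamma\|_{L^2}\lesssim[\xi],\qquad\|\gamma'\|_{L^2}+\|\gamma'\|_{C^1}+\varepsilon^{1/2}\|\gamma\|_{L^\infty}\lesssim\|\xi\|.\tag{4.2}
$$
*On the part of $\Sigma\setminus T$ inside the tubes,*
$$
|M|+|\gamma_z|+d\,|\nabla_\Sigma Y_z|+d\,|(M^\top n)_\tau|+\varepsilon d\,|Y\cdot n|\lessapprox\varepsilon^{1/2}\|\xi\|.\tag{4.3}
$$
*Furthermore,*
$$
\|w\nabla X\|_{L^2(\Omega)}+\|d^{-1}\nabla_\Sigma X\|_{L^2(\Sigma)}+\|\nabla_\Sigma X_z\|_{L^2(\Sigma)}\lessapprox\|v\|,\tag{4.4}
$$
$$
\|\nabla X\|_{(L^2+L^\infty)(\Omega)}+\|\nabla_\Sigma X\|_{(L^2+L^\infty)(\Sigma)}\lessapprox\|v\|.\tag{4.5}
$$

*Proof.* The bounds (4.2) follow from the Poincaré and Sobolev inequalities on an interval of length $\pi R$. We also use that every derivative of $\xi$ is bounded by the differences of neighboring nodal values.

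On $\Sigma\setminus T$, near the end $s=0$, we have $|\theta|\lessapprox\varepsilon$, the function $\xi$ is constant, and $\zeta=-(\xi-\bar\xi)\theta$. Thus $|\gamma'|$ and $|\gamma_z|=|\xi\sin\theta+\zeta\cos\theta|$ are $\lessapprox\varepsilon\|\xi\|_{L^\infty}$. There we also have $|\nabla_\Sigma s|+|n_x|+|n_y|\lessapprox1/d$. This gives (4.3).

For $Y$, the last two estimates follow from (4.1)–(4.3), since the integral of $w^2$ over a cross-section of a tube is $O(L)$. For $X_\psi$, they follow from Lemma 3.3(c) and from
$$
|\nabla X_\psi|\lesssim|\psi|+|\nabla\psi|,\qquad|\nabla_\Sigma X_\psi|\le|\nabla\psi|+|A||\psi|.\qquad∎
$$

### 4.2. The functional

We use the classical principle that traveling waves are critical points of the energy minus $W$ times the momentum; compare [17]. Let $J=\operatorname{cof}(\nabla\Phi)\,n$, which depends only on $\nabla_\Sigma X$. We define
$$
\begin{aligned}
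\mathcal F(v)={}&\int_\Sigma\Big(|J|-J_z+\frac{\varepsilon^2}2(z+X_z)^2J_z\Big)+\frac12\int_\Omega\big|(\nabla\Phi)^{-\top}(u+\nabla\varphi)\big|^2\det\nabla\Phi\\
&-W\int_\Omega e_x\cdot(\operatorname{cof}\nabla\Phi-I)(u+\nabla\varphi)-W\int_\Sigma\varphi\,n_x .
\end{aligned}
$$
The first line contains the area, the gravitational energy and the kinetic energy of (1.6). The second line is the momentum term. Subtracting $J_z$ makes the area finite and does not affect variations with bounded support.

We differentiate under the integral signs. By Stokes' theorem, the first variation of the gravitational term in the direction $\tilde v$ is
$$
\varepsilon^2\int_\Sigma(z+X_z)\,\tilde X\cdot J,\tag{4.6}
$$
and we always use it in this form.

At a fixed point in space, the variation of $u_*$ is $\nabla(\tilde\varphi-\tilde X\cdot u_*)$, where $\tilde\varphi$ and $\tilde X$ are composed with $\Phi^{-1}$. For smooth $v$ and $\tilde v$ with bounded support, it follows that
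$$
\mathcal F'(v)[\tilde v]=\int_{\Sigma_*}\mathcal B_*\,\tilde X\cdot n_*+\int_{\Omega_*}U_*\cdot\nabla(\tilde\varphi-\tilde X\cdot u_*).\tag{4.7}
$$

Let $\mathcal X\subset E$ be the Banach space with the norm
$$
\|v\|_{\mathcal X}=\|v\|+\|\psi\|_{C^{1,1/2}}+\|\nabla\varphi\|_{C^{1/2}} .
$$
By (4.2), we have $\|\nabla X\|_{C^{1/2}}\lesssim\|v\|_{\mathcal X}$.

Let $\mathcal Y$ be the space of all $f\in E^*$ that, on smooth triples with bounded support, have a representation
$$
f[(0,\tilde\psi,\tilde\varphi)]=\int_\Sigma\big(f_0\tilde\psi+f_1\cdot\nabla\tilde\psi+f_2\tilde\varphi\big)+\int_\Omega f_3\cdot\nabla\tilde\varphi\tag{4.8}
$$
with $f_k\in C^{1/2}$. Its norm is $\|f\|_{E^*}+\inf\sum_k\|f_k\|_{C^{1/2}}$. A bulk integral of $X_{\tilde\psi}$ or $\nabla X_{\tilde\psi}$ against a $C^{1/2}$ coefficient takes this form after integration along the normals.

**Proposition 4.2.** *We have $\|\mathcal F'(0)\|_{\mathcal Y}\lessapprox\varepsilon^{1/2}$. The form $\mathcal F''(0)$ is bounded on $E$. If $\|v\|_{\mathcal X}\le\varepsilon^{1/4}$, then*
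$$
\|\mathcal F'''(v)[v_1,v_2,\cdot\,]\|_{\mathcal Y}\lessapprox\|v_1\|_{\mathcal X}\|v_2\|_{\mathcal X}.\tag{4.9}
$$

*Proof.* **Step 1. The error.** By (4.7),
$$
\mathcal F'(0)[v]=\int_\Sigma\big(\mathbf t\cdot Y+(\mathbf t\cdot n)\psi+(U\cdot n)\varphi\big),\qquad\mathbf t=\mathcal Bn-(U\cdot n)u=\mathcal O(\varepsilon d^{-2}).
$$
The Hölder norms of the coefficients are $\lessapprox\varepsilon$. The tunnels have area $O(1/\varepsilon)$, so Proposition 3.2(c) gives
$$
\int_\Sigma w^{-2}|\mathbf t|^2+\int_\Sigma d\,(U\cdot n)^2\lessapprox\varepsilon .
$$
Together with Lemma 3.3(a), this controls the terms with $\psi$ and $\varphi$.

The integral of $\mathbf t\cdot Y$ over $\Sigma\setminus T$ is $\lessapprox\varepsilon\|\gamma\|_{L^\infty}$. By Proposition 3.2(d), the integral over $T$ is $\lessapprox\varepsilon^2\int_0^{\pi R}|\xi|\,ds$. Both are $\lessapprox\varepsilon^{1/2}\|\xi\|$.

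**Step 2. The Hölder part of (4.9).** The functional $\mathcal F'(v)$ has the form (4.8). Its coefficients are smooth functions of the position and of $\nabla X$, $\nabla\varphi$ and $\varepsilon^2X_z$, or integrals of such functions along the normals. Their derivatives are bounded uniformly in $\varepsilon$. The claim follows because $C^{1/2}$ is an algebra.

It remains to bound $\mathcal F'''(v)[v_1,v_2,v_3]$ by $L^C\|v_1\|_{\mathcal X}\|v_2\|_{\mathcal X}\|v_3\|$.

**Step 3. The bulk terms.** The kinetic density is a quadratic form in $u+\nabla\varphi$ whose coefficients are smooth in $\nabla X$. Each term of its third derivative is bounded by a product of some gradients $\nabla X_i$ and two velocity factors, chosen from $u$, $\nabla\varphi$ and the $\nabla\varphi_i$. Each index $i=1,2,3$ occurs exactly once.

We bound each factor $u$ by $Cw$ and pair it with a gradient $\nabla X_i$, starting with $\nabla X_3$ if it is present. By (4.4), we then have two factors in $L^2$. All other factors are bounded, unless $\nabla X_3$ remains unpaired. In that case both velocity factors lie in $L^2\cap L^\infty$, and we use (4.5).

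The momentum term contributes $W|\nabla X_i||\nabla X_j||\nabla\varphi_k|$ with $\{i,j,k\}=\{1,2,3\}$. It is treated in the same way, because $W\lessapprox w$.

**Step 4. The area.** On a set $\{d\le C\}$, the gradients $\nabla_\Sigma X_i$ lie in $L^2$ by (4.4), and the bound is immediate. For $C$ large we have $n_z\ge\frac12$ on the complement, and we write
$$
|J|-J_z=\frac{J_x^2+J_y^2}{|J|+J_z}.
$$
Both $J_x$ and $J_y$ are linear in $\nabla_\Sigma z+\nabla_\Sigma X_z$. So the density is a quadratic form in this vector, with coefficients that are smooth in $\nabla_\Sigma X$. Step 3 applies with $\nabla_\Sigma z$, $\nabla_\Sigma X_z$ and $L^C/d$ in place of $u$, $\nabla\varphi$ and $w$.

**Step 5. Gravity.** Write $m_i=|\nabla_\Sigma X_i|$. By (4.6), we have to bound
$$
\varepsilon^2\int_\Sigma\big(|X_{1,z}|m_2+|X_{2,z}|m_1+|z+X_z|m_1m_2\big)|X_3| .
$$
On $T$, we use
$$
\varepsilon|z+X_z|\lesssim1,\quad\varepsilon|X_{i,z}|\lesssim\|v_i\|_{\mathcal X},\quad\|m_i\|_{L^2}\lesssim\|v_i\|,\quad\varepsilon\|X_3\|_{L^2}\lesssim\|v_3\|.
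$$
On $\Sigma\setminus T$, we use (4.2) and (4.3), which give
$$
|z+X_z|\lessapprox1,\quad|X_{i,z}|\lesssim\|v_i\|_{\mathcal X},\quad\|m_i\|_{L^2}\lessapprox\varepsilon^{-1/2}\|v_i\|,\quad\|X_3\|_{L^2}\lessapprox\varepsilon^{-3/2}\|v_3\|.
$$
In both cases the powers of $\varepsilon$ cancel. This proves (4.9).

Finally, the same pairings write each term of $\mathcal F''(0)$ as a product of two $L^2$ factors. So this form is bounded on $E$. ∎

## 5. The linearized problem

We define $\mathcal L:E\to E^*$ and its quadratic form by
$$
\mathcal Lv[\tilde v]=\mathcal F''(0)[v,\tilde v]+\sum_i\lambda_i(\psi)\lambda_i(\tilde\psi),\qquad Q(v)=\mathcal Lv[v].
$$
The main result of this section is the following.

**Proposition 5.1.** *For every $f\in\mathcal Y$ there is a unique $v\in E$ with $\mathcal Lv=f$. It satisfies $\|v\|_{\mathcal X}\lessapprox\|f\|_{\mathcal Y}$.*

We split $E$ orthogonally into $E_+$ and $E_-$. The space $E_+$ is defined by $\bar\xi_j=0$ for all $j$. The space $E_-$ consists of the dilations $(\xi,0,0)$, in which every $\xi_j$ is constant.

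**Lemma 5.2.** *We have $\|v\|^2\lessapprox Q(v)$ on $E_+$, and $\|v\|^2\lessapprox-Q(v)$ on $E_-$.*

*Proof of Proposition 5.1 assuming Lemma 5.2.* For $v=v_++v_-$ with $v_\pm\in E_\pm$, symmetry gives
$$
\|v\|^2\lessapprox Q(v_+)-Q(v_-)=\mathcal Lv[v_+-v_-].
$$
By the Lax–Milgram lemma there is a unique solution, and $\|v\|\lessapprox\|f\|_{E^*}$.

For the Hölder bounds we use the identities (5.1) and (5.2) below. After averaging the coefficients of $f$ over the two reflections, we may use test functions without symmetry. For all smooth $\tilde\psi$ and $\phi$ with bounded support, we obtain
$$
\int_\Sigma\big(\nabla\psi\cdot\nabla\tilde\psi+V_\varepsilon\psi\tilde\psi\big)=\int_\Sigma\big(\hat\varphi\operatorname{div}_\Sigma(\tilde\psi U_\tau)+g_0\tilde\psi+g_1\cdot\nabla\tilde\psi\big),
$$
$$
\int_\Omega\nabla\hat\varphi\cdot\nabla\phi=\int_\Sigma\big(\operatorname{div}_\Sigma(\psi U_\tau)+g_2\big)\phi+\int_\Omega g_3\cdot\nabla\phi .
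$$
The $g_k$ collect the coefficients of $f$, the penalty, and the terms with $Y$. By (4.2), we have $\|g_k\|_{C^{1/2}}\lessapprox\|f\|_{\mathcal Y}$.

Both equations are unchanged if a constant is added to $\hat\varphi$. On any ball of small fixed radius, we may therefore assume that $\hat\varphi$ is bounded in $H^1$ by $L^C\|f\|_{\mathcal Y}$. The same holds for $\psi$, by Lemma 3.3(c).

We now apply the local $W^{1,p}$ and Schauder estimates for the Laplacian and its Neumann problem on shrinking balls. Their constants are uniform by Proposition 3.2(a).

1. The trace of $\hat\varphi$ lies in $L^4$, so the first equation gives $\psi\in W^{1,4}$.
2. The Neumann datum then lies in $L^4\subset W^{-1/6,6}$, so $\hat\varphi\in W^{1,6}\subset C^{1/2}$.
3. The first equation now gives $\psi\in C^{1,1/2}$.
4. The second equation gives $\hat\varphi\in C^{1,1/2}$.

On balls that do not meet $\Sigma$, only the last step is needed. ∎

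The rest of the section proves Lemma 5.2. By density, we may take $v$ smooth with bounded support. We call a term *negligible* if it is $O(\varepsilon^{1/20}\|v\|^2)$, and we denote such terms by $\mathcal E$.

### 5.1. The second variation

**Lemma 5.3.** *Let $v^\perp=(0,\psi,\varphi)$ and $v^\xi=(\xi,0,0)$. Set $V_\varepsilon=-|A|^2+\varepsilon^2n_z+U_\tau\cdot\partial_nu+H\mathcal B$. Then*
$$
\mathcal F''(0)[v^\perp,v^\perp]=\int_\Sigma\big(|\nabla\psi|^2+V_\varepsilon\psi^2-2\hat\varphi\operatorname{div}_\Sigma(\psi U_\tau)\big)+\int_\Omega|\nabla\hat\varphi|^2,\tag{5.1}
$$
$$
\begin{aligned}
\mathcal F''(0)[v^\xi,v^\perp]={}&\int_\Sigma\Big(M^\top n\cdot\nabla\psi+\psi\big(\mathcal B\operatorname{div}_\Sigma Y-A:M+\varepsilon^2Y_z-u\cdot MU_\tau\big)\Big)\\
&+\int_\Omega\big((\operatorname{tr}M)U-MU-M^\top u\big)\cdot\nabla\hat\varphi .
\end{aligned}\tag{5.2}
$$

*Proof.* For (5.1), we differentiate (4.7) along $tv^\perp$ with $\tilde v=v^\perp$. The surface integral contributes
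$$
\int_\Sigma\psi\Big(-\Delta_\Sigma\psi+\big(-|A|^2+\varepsilon^2n_z+U\cdot\partial_nu+H\mathcal B\big)\psi+U\cdot\nabla\hat\varphi\Big).
$$
On $\Sigma$ we have $\partial_nX_\psi=0$. So the $t$-derivative of $\tilde\varphi-\tilde X\cdot u_*$ at a fixed point of $\Sigma$ is $-\psi(2\partial_n\hat\varphi+\psi\,n\cdot\partial_nu)$. Since $\operatorname{div}U=0$, the bulk integral contributes
$$
\int_\Omega|\nabla\hat\varphi|^2+\int_\Sigma\psi\,U\cdot\nabla\hat\varphi-\int_\Sigma(U\cdot n)\,\psi\,(2\partial_n\hat\varphi+\psi\,n\cdot\partial_nu).
$$
Adding the two and integrating by parts gives (5.1).

For (5.2), we differentiate $\mathcal F'(tv^\xi)[v^\perp]$. The second derivative of $|J|$ in the directions $X$ and $\tilde X$ is
$$
\operatorname{div}_\Sigma X\operatorname{div}_\Sigma\tilde X-\sum_{k,l}(\tau_k\cdot\partial_{\tau_l}X)(\tau_l\cdot\partial_{\tau_k}\tilde X)+(\nabla X^\top n)_\tau\cdot(\nabla\tilde X^\top n)_\tau,\tag{5.3}
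$$
where $\tau_1,\tau_2$ is an orthonormal tangent frame. For $Y$ and $\psi n$, this equals $\psi(H\operatorname{div}_\Sigma Y-A:M)+M^\top n\cdot\nabla\psi$.

We have $u_*\circ\Phi=(I+tM)^{-\top}u$. So the rest of the surface integral in (4.7) contributes the integrand
$$
\psi\big((\mathcal B-H)\operatorname{div}_\Sigma Y+\varepsilon^2Y_z-u\cdot MU\big).
$$
The bulk integral in (4.7), pulled back to $\Omega$, is
$$
\int_\Omega\det(I+tM)\,(I+tM)^{-1}\big((I+tM)^{-\top}u-We_x\big)\cdot\nabla\big(\varphi-X_\psi\cdot(I+tM)^{-\top}u\big).
$$
Its derivative is the bulk term in (5.2) plus $\int_\Sigma(U\cdot n)\,\psi\,u\cdot Mn$. The sum of these contributions is (5.2). ∎

### 5.2. The contribution of the bending

**Lemma 5.4.** *For every $\xi$,*
$$
Q(v^\xi)=\int_T|M^\top n|^2+\int_\Omega|M^\top u|^2+2\pi W\sum_j\kappa_j\int_0^{\pi R_j}\Big(\zeta_j\beta_j-\frac{\xi_j\bar\xi_j}{R_j}\Big)ds+O([\xi]\|\xi\|)+\mathcal E .\tag{5.4}
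$$
*If $v\in E_+$, then*
$$
\mathcal F''(0)[v^\xi,v^\perp]=\int_TM^\top n\cdot\nabla\psi-\int_\Omega M^\top u\cdot\nabla\hat\varphi+O\big([\xi]\,\|\nabla\hat\varphi\|_{L^2(K)}\big)+\mathcal E .\tag{5.5}
$$

*Proof.* Outside $K$, the matrix $M$ has rank at most one and $Mu=0$. On $K$, whose cross-sections have area $O(\varepsilon^{-2})$, we have
$$
|u|\lesssim\varepsilon,\qquad|M|\lesssim|\gamma'|+\varepsilon|\gamma|,\qquad|Mu|\lesssim\varepsilon^2|\gamma|,\qquad|\sigma_2(M)|\lesssim\varepsilon|\gamma||\gamma'|.\tag{5.6}
$$
Here $\sigma_2(M)$ is the coefficient of $t^2$ in $\det(I+tM)$.

**Step 1. The surface terms in (5.4).** On $T$, the first two terms of (5.3) cancel because $M$ has rank at most one. The third is $|M^\top n|^2$, where
$$
M^\top n=-\frac R\rho\,\beta\sin\alpha\;e_\theta .
$$
For the same reason, the second derivative of $J_z$ vanishes there. On $\Sigma\setminus T$, Step 4 of the proof of Proposition 4.2 bounds the second derivative of $|J|-J_z$ by $L^C(|\nabla_\Sigma Y_z|+|M|/d)^2$. Its integral is negligible by (4.3).

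Gravity contributes
$$
\varepsilon^2\int_\Sigma\Big((Y_z+z\operatorname{div}_\Sigma Y)\,Y\cdot n-z\,Y\cdot(M^\top n)_\tau\Big).
$$
The part over $T$ is $O([\xi]\|\xi\|)$, since $\varepsilon|z|\lesssim1$. On $\Sigma\setminus T$, the integrand is $\lessapprox\|\xi\|^2/d$ by (4.2) and (4.3), and it is supported in the tubes. That part is therefore negligible.

**Step 2. The bulk terms in (5.4).** The second derivative of the kinetic density is
$$
|M^\top u|^2+2Mu\cdot M^\top u-2(\operatorname{tr}M)\,u\cdot Mu+|u|^2\sigma_2(M).
$$
The last three terms vanish outside $K$. By (5.6), their integral is $O([\xi]\|\xi\|)$.

The momentum term is $-2W\int_\Omega u\cdot(\nabla Y_y\times\nabla Y_z)$. By (4.1),
$$
\nabla Y_y\times\nabla Y_z=\chi_j\,\partial_r\chi_j\,\frac R\rho\Big(\zeta\beta-\frac{\xi\bar\xi}R\Big)e_\alpha .
$$
On the support of this field, $\Omega$ differs from $\{z<0\}$ by a set of volume $\lessapprox\varepsilon^{-2}$, on which $W|u||M|^2\lessapprox\varepsilon^3\|\xi\|^2$. Up to a negligible error, we may thus integrate over $\{z<0\}$.

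The volume element is $(\rho/R)\,r\,dr\,d\alpha\,ds$. Moreover, $\int u\cdot e_\alpha\,r\,d\alpha=2\pi\kappa$ and $\int\chi_j\partial_r\chi_j\,dr=-\frac12$. This gives the sum in (5.4).

**Step 3. The mixed term.** Let $\bar\xi=0$. Outside $K$, the matrix $M$ is then a multiple of $e_\rho\otimes e_\theta$, so $\operatorname{tr}M=0$ and $MU=0$.

On $T$, we also have $\operatorname{div}_\Sigma Y=0$ and $MU_\tau=0$. Since $e_\theta$ is a principal direction, $A:M=0$ as well. The integral of $\varepsilon^2Y_z\psi$ over $T$ is $O(\varepsilon\|v\|^2)$.

On $\Sigma\setminus T$, (4.3) bounds the surface integrand of (5.2) by $L^C\varepsilon^{1/2}\|\xi\|\,d^{-1}(|\nabla\psi|+w|\psi|)$. Its integral is negligible by Proposition 3.2(a).

On $K$, we have $|\operatorname{tr}M|\lesssim\varepsilon|\gamma|$. Hence $\|(\operatorname{tr}M)u-Mu\|_{L^2(K)}\lesssim[\xi]$.

The remaining term is $-W\int_\Omega F\cdot\nabla\hat\varphi$, where
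$$
F=(\operatorname{tr}M)e_x-Me_x=\operatorname{curl}(e_x\times Y).
$$
This field is divergence-free and vanishes outside $K$. On $\Sigma$, (4.3) gives $|F\cdot n|\lessapprox\varepsilon^{3/2}\|\xi\|$. So the term equals $-W\int_\Sigma\hat\varphi\,F\cdot n$, which is $\lessapprox\varepsilon\|v\|^2$ by Lemma 3.3(a). ∎

### 5.3. Proof of Lemma 5.2

**Step 1. The sign of the momentum term.** On $E_-$ we have $\zeta=\beta=0$ and $\|v\|=[\xi]$. Then $M^\top n=0$ on $T$, and $M^\top u=(\gamma\cdot u)\nabla\chi_j$ has $L^2$ norm $O([\xi])$. Since $W/R_j$ is comparable to $\varepsilon^2L$, (5.4) gives $-Q(v)\gtrsim L\|v\|^2$.

From now on, let $v\in E_+$. Then $\zeta'=-\xi/R$, and $\zeta$ vanishes at $0$, $\pi R/2$ and $\pi R$. By Wirtinger's inequality, $\int\zeta^2\le\frac14\int\xi^2$. Hence
$$
\int_0^{\pi R}\zeta\beta\,ds=\frac1R\int_0^{\pi R}(\xi^2-\zeta^2)\,ds\ge\frac3{4R}\int_0^{\pi R}\xi^2\,ds .
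$$

Set $q=\nabla\hat\varphi-M^\top u$. By (5.6), we have $\|\nabla\hat\varphi\|_{L^2(K)}\le\|q\|_{L^2(K)}+C\|\xi\|$. We add (5.1), (5.4) and twice (5.5), and complete the squares. For some $c_1>0$, this gives
$$
\begin{aligned}
Q(v)\ge{}&\int_\Sigma\Big(|\nabla\psi-\mathbf 1_T\beta\sin\alpha\,e_\theta|^2+V_\varepsilon\psi^2-2\hat\varphi\operatorname{div}_\Sigma(\psi U_\tau)\Big)+\int_{\Omega\setminus K}|q|^2+\frac12\int_K|q|^2\\
&+\sum_i\lambda_i(\psi)^2+c_1L[\xi]^2-C[\xi]\|\xi\|+\mathcal E .
\end{aligned}\tag{5.7}
$$

**Step 2. Reduction to the funnel.** Let $r_\varepsilon=\varepsilon^{-1/8}$. Let $\Sigma_{\rm in}$ be the part of $\Sigma$ where $r\le r_\varepsilon$ for some $j$, and let $\Sigma_{\rm out}$ be its complement.

On $\Sigma_{\rm out}$ we have $|V_\varepsilon-\varepsilon^2|\lessapprox w^2/d$. So we may replace $V_\varepsilon$ by $\varepsilon^2$ there.

In the coupling term, we split off $F=(1-\sum_j\chi(r/r_\varepsilon))\,\psi U_\tau$. This field satisfies $|F|\lessapprox w|\psi|$ and $|\operatorname{div}_\Sigma F|\lessapprox w|\nabla\psi|+w^2|\psi|$. On its support, $w\lesssim1/r_\varepsilon$. By Lemma 3.3(b) with $\tau=1$, its contribution is $\lessapprox r_\varepsilon^{-1/2}\|v\|^2$, which is negligible.

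On $\Sigma_{\rm in}$, Proposition 3.2(b) lets us replace the metric, $V_\varepsilon$ and $U_\tau$ by their counterparts on the funnel. By Lemma 3.3(a), the error is $O(\varepsilon^{1/2}r_\varepsilon^2\|v\|^2)$, which is negligible. From here on, the area element on $\Sigma_{\rm in}$ is $h\,d\alpha\,dl=h\nu^{-1}d\alpha\,ds$. The coupling term has become
$$
-2\kappa\iint\frac{\chi(h/r_\varepsilon)}{h\nu}\,\hat\varphi\,\partial_\alpha\psi\,d\alpha\,ds .
$$

For $r\le r_\varepsilon^2$, the vector $M^\top u$ is parallel to $e_\theta$. In adapted coordinates we therefore have
$$
|q|^2\ge|\partial_r\hat\varphi|^2+r^{-2}|\partial_\alpha\hat\varphi|^2-C\varepsilon^{1/2}|\nabla\hat\varphi|^2 .
$$

**Step 3. The estimate in each cross-section.** Let $\psi_m$ and $\hat\varphi_m$ be the components in the span of $\cos m\alpha$ and $\sin m\alpha$. Write $|\cdot|_\alpha$ for the norm of $L^2(d\alpha)$.

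Fix $s$ with $h(s)\le r_\varepsilon$. Minimizing the Dirichlet integral on the annulus $h<r<r_\varepsilon^2$, with given inner boundary values, yields
$$
\int_h^{r_\varepsilon^2}\Big(|\partial_r\hat\varphi_m|_\alpha^2+\frac{m^2}{r^2}|\hat\varphi_m|_\alpha^2\Big)r\,dr\ge m\tanh\Big(m\log\frac{r_\varepsilon^2}h\Big)|\hat\varphi_m(h)|_\alpha^2\ge m(1-2r_\varepsilon^{-2})|\hat\varphi_m(h)|_\alpha^2 .
$$
The coupling term in this cross-section and mode is at least $-2\kappa m(h\nu)^{-1}|\hat\varphi_m(h)|_\alpha|\psi_m|_\alpha$. The sum of the two is thus at least
$$
-(1+3r_\varepsilon^{-2})\frac{2am}{h^2\nu^2}|\psi_m|_\alpha^2 .
$$
Since $h\nu\ge a$, the part with $r_\varepsilon^{-2}$ is negligible after summation and integration. The rest is exactly the last term of $V_m$.

Set $\beta_1=\mathbf 1_T\beta\sin\alpha$ and $\beta_m=0$ for $m\neq1$, where the index now refers to the mode. We have shown that
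$$
\begin{aligned}
Q(v)\ge{}&\sum_m\int_{\Sigma_{\rm in}}\big(|\partial_l\psi_m-\beta_m|^2+V_m\psi_m^2\big)+\int_{\Sigma_{\rm out}}\big(|\nabla\psi|^2+\varepsilon^2\psi^2\big)\\
&+\sum_i\lambda_i(\psi)^2+c_1L[\xi]^2-C[\xi]\|\xi\|+\mathcal E .
\end{aligned}\tag{5.8}
$$

**Step 4. The positive solutions.** Let $\mu=r_\varepsilon^{-1/2}$, and set
$$
p_0=\sqrt{1-\nu^2}+\mu,\qquad p_m=\nu+\mu\quad(m\ge1).
$$
These functions are constant on $T$. By Jacobi's substitution, the $m$-th integral in (5.8) therefore equals
$$
\int_{\Sigma_{\rm in}}\Big(\big|p_m\partial_l(\psi_m/p_m)-\beta_m\big|^2+\frac{(-\Delta_0+V_m)p_m}{p_m}\,\psi_m^2\Big),
$$
plus boundary terms at $h=r_\varepsilon$.

On that boundary, $h|\partial_lp_m|/p_m\lessapprox(r_\varepsilon\mu)^{-1}=\mu$. Also $|\psi|_\alpha\lesssim\|\psi\|$ there, by the trace inequality. So the boundary terms are negligible.

Up to the harmless error from the cutoff of $h$, (3.2) gives
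$$
\frac{(-\Delta_0+V_0)p_0}{p_0}=\frac{\mu V_0}{p_0}\ge\frac{\mathbf 1_T}{a^2}-\frac{C\mu}{h^2},
$$
$$
\frac{(-\Delta_0+V_m)p_m}{p_m}=V_m-V_1+\frac{\mu V_1}{p_m}\ge\frac{(m-1)^2-C\mu}{h^2}\qquad(m\ge1).
$$
Here we used that $p_0\gtrsim1$ where $V_0<0$, and $p_1\gtrsim1$ where $V_1<0$. The terms with $\mu$ are negligible. Hence
$$
Q(v)\ge D+c_1L[\xi]^2-C[\xi]\|\xi\|+\mathcal E,\tag{5.9}
$$
where
$$
\begin{aligned}
D={}&\sum_m\int_{\Sigma_{\rm in}}\big|p_m\partial_l(\psi_m/p_m)-\beta_m\big|^2+\int_T\frac{\psi_0^2}{a^2}+\sum_{m\ge2}\int_{\Sigma_{\rm in}}\frac{\psi_m^2}{h^2}\\
&+\int_{\Sigma_{\rm out}}\big(|\nabla\psi|^2+\varepsilon^2\psi^2\big)+\sum_i\lambda_i(\psi)^2 .
\end{aligned}
$$

**Step 5. Control of the bending.** Since $\psi$ is even in $x$, we have $\psi_1=f(s)\sin\alpha$. On $T$,
$$
(f-\xi)'=(f'-\beta)-\zeta/R,\qquad\text{so}\qquad\|(f-\xi)'\|_{L^2}^2\lesssim D+[\xi]^2 .
$$
The average of $f-\xi$ against $k(s-s_i)$ is $\lambda_i(\psi)-\xi(s_i)$. Comparing neighboring averages, we find
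$$
\sum_i|\xi(s_i)-\xi(s_{i-1})|^2\lesssim D+[\xi]^2 .
$$
This controls $\xi'$, and hence $f'$. The Poincaré inequality between neighboring nodes then gives
$$
\|\xi\|^2+\|f\|_{H^1(T)}^2\lesssim D+[\xi]^2 .
$$
As $L$ is large, the term $C[\xi]\|\xi\|$ in (5.9) can now be absorbed. Thus
$$
D+\|\xi\|^2+\|f\|_{H^1(T)}^2\lesssim Q(v)+\mathcal E .\tag{5.10}
$$

**Step 6. Control of $w\psi$.** Let $r_\varepsilon\le r\le\delta/\varepsilon$. We integrate $\partial_r\psi$ from $r$ to a radius in $[\delta/(2\varepsilon),\delta/\varepsilon]$ and average over that radius. This gives $|\psi(r)|_\alpha^2\lesssim LD$. Hence $\int_{\Sigma_{\rm out}}w^2\psi^2\lessapprox D$.

The modes $m\ge2$ on $\Sigma_{\rm in}$, and the modes $m=0,1$ on $T$, are controlled by (5.10). It remains to treat $m=0,1$ on a component of $\Sigma_{\rm in}\setminus T$. On such a component, $\int dl/h\lessapprox1$.

Up to a bounded factor, $p_0$ increases toward the circle $h=r_\varepsilon$, while $p_1$ increases toward $T$. Let $l_m$ be the end toward which $p_m$ increases. Integrating $\partial_l(\psi_m/p_m)$ from $l_m$, we get
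$$
|\psi_m(l)|_\alpha\lesssim|\psi_m(l_m)|_\alpha+\int\big|p_m\partial_l(\psi_m/p_m)\big|_\alpha\,dl\lessapprox D^{1/2}+\|f\|_{H^1(T)} .
$$
The integral of $w^2$ over the component is $\lessapprox1$. We conclude that
$$
\|\xi\|^2+\|w\psi\|_{L^2}^2\lessapprox Q(v)+\mathcal E .\tag{5.11}
$$

**Step 7. Conclusion.** We return to (5.7). We have $|V_\varepsilon|\lessapprox w^2$ and $\|M^\top u\|_{L^2}\lessapprox\|\xi\|$. By Lemma 3.3(b), the coupling term is bounded by
$$
L^C\|\nabla\hat\varphi\|_{L^2}\big(\tau^{1/2}\|\nabla\psi\|_{L^2}+\tau^{-1/2}\|w\psi\|_{L^2}\big).
$$
We choose $\tau$ to be a sufficiently large negative power of $L$ and obtain
$$
\|\nabla\psi\|_{L^2}^2+\|\nabla\hat\varphi\|_{L^2}^2\lesssim Q(v)+L^C\big(\|\xi\|^2+\|w\psi\|_{L^2}^2\big)+\mathcal E .
$$
Together with (5.11), this gives $\|v\|^2\lessapprox Q(v)+C\varepsilon^{1/20}\|v\|^2$. The last term is absorbed for small $\varepsilon$. ∎

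## 6. Proof of the main theorems

### 6.1. The fixed point

We first solve the penalized equation
$$
\mathcal F'(v)[\tilde v]+\sum_i\lambda_i(\psi)\lambda_i(\tilde\psi)=0\qquad\text{for all }\tilde v\in E.\tag{6.1}
$$
Set $\mathcal N(v)=\mathcal F'(v)-\mathcal F'(0)-\mathcal F''(0)[v,\cdot\,]$. Then (6.1) is equivalent to
$$
v=-\mathcal L^{-1}\big(\mathcal F'(0)+\mathcal N(v)\big).
$$
On the closed ball of radius $\varepsilon^{1/4}$ in $\mathcal X$, (4.9) and Taylor's formula give
$$
\|\mathcal N(v_1)-\mathcal N(v_2)\|_{\mathcal Y}\lessapprox\varepsilon^{1/4}\|v_1-v_2\|_{\mathcal X}.
$$
By Propositions 4.2 and 5.1, the fixed point map is a contraction of this ball. Its fixed point satisfies $\|v\|_{\mathcal X}\lessapprox\varepsilon^{1/2}$. Together with (4.2), this gives the estimates in Theorem 1.2.

The field $X$ is defined on the half space $\{z<\delta/\varepsilon\}$, which contains $\overline\Omega$, and its Lipschitz constant there is small. So $\Phi$ is an embedding. It commutes with both reflections. For the same reason, (6.1) also holds for test functions $\tilde\psi$ and $\tilde\varphi$ without symmetry.

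### 6.2. The penalty vanishes

Testing (6.1) with $(0,0,\tilde\varphi)$ gives $\int_{\Omega_*}U_*\cdot\nabla\tilde\varphi=0$. The field $u_*$ is curl-free and continuous up to the boundary. It is therefore harmonic in $\Omega_*$, and $U_*\cdot n_*=0$ on $\Sigma_*$.

Let $\mathcal G_*=\frac12|u_*|^2-Wu_{*,x}$. For a test triple with $\tilde\varphi=0$, the bulk terms of $\mathcal F'(v)$ equal
$$
\int_{\Omega_*}\big(\mathcal G_*\operatorname{div}\tilde X-u_*\cdot(\nabla\tilde X)U_*\big)=\int_{\Omega_*}\operatorname{div}\big(\mathcal G_*\tilde X-(u_*\cdot\tilde X)U_*\big)=\int_{\Sigma_*}\mathcal G_*\,\tilde X\cdot n_* .
$$

Now test with $(0,\tilde\psi,0)$. The field $Y$ is smooth, and $|J|$ is a smooth function of the position, $\psi$ and $\nabla\psi$ that is uniformly convex in $\nabla\psi$. So $\psi\in C^{1,1/2}$ solves a quasilinear elliptic equation in divergence form with a $C^{1/2}$ right-hand side. Difference quotients and Schauder theory [9] show that $\psi$ is locally $C^{2,1/2}$.

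Hence $\mathcal B_*$ is continuous, and (6.1) becomes
$$
\int_\Sigma(\mathcal B_*\circ\Phi)\,(\tilde Y+\tilde\psi n)\cdot J+\sum_i\lambda_i(\psi)\lambda_i(\tilde\psi)=0 .\tag{6.2}
$$
By approximation, this holds for all continuous $\tilde\psi$ with bounded support.

We choose $\tilde\xi$ with the nodal values $\tilde\xi(s_i)=\lambda_i(\psi)$, and we set
$$
\tilde\psi=-\frac{\tilde Y\cdot J}{n\cdot J}.
$$
Then the integral in (6.2) vanishes. On $T$ we have $n=-e_r$ and $J=n+O(\varepsilon^{1/4})$, so
$$
\tilde\psi=\tilde\xi\sin\alpha+O(\varepsilon^{1/4}|\tilde\gamma|).
$$
Moreover, $\|\tilde\gamma\|_{L^2}^2\lessapprox\sum_i\lambda_i(\psi)^2$ by (4.2). Therefore (6.2) yields
$$
\sum_i\lambda_i(\psi)^2\lessapprox\varepsilon^{1/4}\sum_i\lambda_i(\psi)^2 .
$$
So all $\lambda_i(\psi)$ vanish. Using (6.2) with $\tilde Y=0$ and arbitrary $\tilde\psi$, we get $\mathcal B_*=0$. Thus $(\Omega_*,u_*)$ solves (1.4).

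### 6.3. Regularity and asymptotics

Suppose that $\Sigma_*$ is locally $C^{k,1/2}$ with $k\ge2$. Schauder theory for the Neumann problem, applied to a local potential, shows that $u_*$ is $C^{k-1,1/2}$ up to the boundary. The equation $\mathcal B_*=0$ then shows that $\Sigma_*$ is $C^{k+1,1/2}$. By induction, the solution is smooth.

Outside a bounded set, $\Sigma_*$ is the normal graph of $\psi$ over the graph of $\eta$. Both functions lie in $H^1\cap C^{1,1/2}$ there. Hence $\Sigma_*$ is the graph of an $H^1$ function that tends to zero with its gradient. The field $u_*$ is square integrable and uniformly Hölder continuous, so it also tends to zero. This proves Theorem 1.2.

For Theorem 1.1, note that every small $c$ has the form $\varepsilon^{1/2}L$, with $L=(2+o(1))|\log c|$. We undo the scaling of Section 1.2. Property 1 follows from Proposition 3.2, because $\Phi$ is an embedding.

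The surface $\Sigma$ lies within Hausdorff distance $L^C$ of the union of the plane and the half circles, and $|X|\le L^C$. After multiplying lengths by $\varepsilon$, this gives property 2.

Finally, the circulations are $\Gamma_j=2\pi\varepsilon^{1/2}\kappa_j$ with $\kappa_j\to2\bar R_j$, and (1.5) is (1.3). Since $\nabla X\to0$ uniformly, the cross-sections of $\Phi(T)$ are asymptotically circles of radius $a_j$. This proves property 3. ∎
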